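\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\inte}{int}
\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Rm}{\mathbf{R}}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rigidity in the hyperboloidal positive mass theorem]
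{Rigidity in the positive mass theorem for hyperboloidal initial data with arbitrary ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the positive mass theorem, including its equality case, for complete initial data sets with an asymptotically hyperbolic ``hyperboloidal'' end: the mass vector is timelike unless the data is a slice of Minkowski spacetime. The result holds in every dimension $n\geq3$ without a spin assumption. The other ends are arbitrary, and a weakly trapped boundary is allowed.
\end{abstract}

\maketitle

\section{Introduction}

An initial data set for the Einstein equations is a Riemannian manifold $(M,g)$ with a symmetric 2-tensor $K$, which plays the role of the second fundamental form of a slice of spacetime. Under the dominant energy condition, a positive mass theorem makes two assertions. The first is that the energy and the linear momentum measured at infinity satisfy $E\geq|\vec P|$. The second, known as rigidity, identifies the data with $E=|\vec P|$. For asymptotically Euclidean data the subject begins with Schoen and Yau \cite{SY} and Witten \cite{Witten}, and the positivity of energy in all dimensions has recently been obtained by Brendle and Wang \cite{BW1,BW2}. In that setting equality is attained by slices of pp-waves, see \cite{HL2,HZ,HH}.

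Slices that reach null infinity are modelled instead on the unit hyperboloid in Minkowski spacetime, so that $g$ approaches the hyperbolic metric and $K$ approaches $g$. The mass of such data was introduced, and shown to be nonnegative on spin manifolds, in \cite{Wang,CH,CJL}. Sakovich \cite{Sakovich} gave a proof without spinors for $n=3$ by solving the Jang equation. Her rigidity statement requires $E=0$ and Wang's asymptotics, and she points out that one would like to assume only $E=|\vec P|$ and general asymptotics.

The inequality was extended to $n\leq7$ by Lundberg \cite{Lundberg} and to all $n$ by Hirsch, Khuri, Lesourd and Zhang \cite{HKLZ}. These works treat manifolds with one end and no boundary, and assume decay of six derivatives of the metric and additional decay of the matter densities. Rigidity is known in two cases: for spin manifolds, by Hirsch, Jang and Zhang \cite{HJZ}, and for $K=g$, by Huang, Jang and Martin \cite{HJM}. For $K=g$ arbitrary ends have been treated in \cite{Tsang,SSW}. Rigidity for non-spin manifolds with $K\neq g$ is stated as an open problem in \cite{HKLZ}. We solve this problem and at the same time remove the additional hypotheses from the inequality. The terminology is explained in Section \ref{secPrelim}.

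\begin{theorem}\label{thMain}
Let $(M,g,K)$ be a complete initial data set of dimension $n\geq3$ which satisfies the dominant energy condition and whose boundary is compact and weakly trapped, or empty. Suppose that it has a hyperboloidal end of order $\tau>n/2$ with finite energy $E$. Then $E\geq|\vec P|$.

Equality holds if and only if $(M,g)$ is isometric to an entire spacelike graph in Minkowski spacetime with second fundamental form $K$. In this case $E=0$.
\end{theorem}

Nothing is assumed about the other ends of $M$. Only $C^{2,\beta}\times C^{1,\beta}$ regularity and decay of $(g,K)$ are used, and the matter densities need not be integrable. The theorem shows that $E>|\vec P|$ as soon as $M$ has a boundary or is not diffeomorphic to $\bR^n$.

We deduce the inequality from the asymptotically Euclidean theorems of \cite{BW2} for $n\geq4$ and of \cite{CLZ} for $n=3$. To this end we cut the end along a large sphere and attach an explicit asymptotically Euclidean exterior built from a quasi-spherical metric, as in \cite{Bartnik,ShiTam}. Related passages from hyperboloidal to Euclidean ends appear in \cite{CWY,CD,OpenAI}.

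For rigidity we follow the variational strategy of Huang and Lee \cite{HL1,HL2} and Hirsch and Huang \cite{HH}. It produces a spacetime containing the data, with a causal Killing field $\xi$ that is asymptotic to a null translation. The main difficulty is to show that $\xi$ is null. Its lapse grows linearly in all directions but one, so the error terms in the natural integral identities need not decay, and we have no control of $\xi$ in the other ends. We avoid both problems by working near the one point at infinity where the translation degenerates. There $W=-\langle\xi,\xi\rangle$ is a nonnegative supersolution of a degenerate elliptic equation, and it decays too fast along horospheres to be nonzero. We then sweep out $M$ by flat hypersurfaces asymptotic to these horospheres, carrying the vanishing of $W$ along with them.

Section \ref{secPrelim} contains definitions and two auxiliary results, which are proven in the appendices. In Section \ref{secDeform} we show that the data either can be deformed in a useful way or carries a causal Killing field. The end is replaced in Section \ref{secReplace} and the inequality follows in Section \ref{secPositivity}. Section \ref{secLength} concerns the function $W$, and rigidity is proven in Section \ref{secRigidity}.

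\section{Preliminaries}\label{secPrelim}

\subsection{Initial data sets}

\begin{definition}
An \emph{initial data set} $(M,g,K)$ consists of a connected manifold of dimension $n\geq3$ with compact, possibly empty, boundary, a metric $g\in C^{2,\beta}_{loc}$ and a symmetric 2-tensor $K\in C^{1,\beta}_{loc}$, where $0<\beta<1$. We set
\[
2\mu=\scal^g+(\tr K)^2-|K|^2,\qquad J=\divg K-d\tr K .
\]
The \emph{dominant energy condition} is $\mu\geq|J|_g$. It is \emph{strict} if $\mu>|J|_g$ everywhere.
\end{definition}

On a hypersurface $\Sigma$ with unit normal $\nu$ we write $H=\divg_\Sigma\nu$, $\theta_\pm=H\pm\tr_\Sigma K$ and $\omega=K(\nu,\cdot)|_{T\Sigma}$. The boundary is \emph{weakly trapped} if, for the normal pointing into $M$, each component satisfies $\theta_+\leq0$ or satisfies $\theta_-\leq0$. It is \emph{strictly trapped} if these inequalities are strict. For $\tilde g=e^{2\phi}g$ and $\tilde K=e^\phi K$ we have
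\begin{equation}\label{eqConf}
\begin{gathered}
e^{2\phi}\tilde\mu=\mu-(n-1)\Delta\phi-\tfrac{(n-1)(n-2)}2|d\phi|^2,\\
e^\phi\tilde J=J+(n-1)K(\nabla\phi,\cdot),\qquad e^\phi\tilde\theta_\pm=\theta_\pm+(n-1)\nu(\phi).
\end{gathered}
\end{equation}

We view $\bH^n$ as the hyperboloid $\{t=\sqrt{1+r^2}\}$ in $\bR^{n,1}$, with metric $b=\frac{dr^2}{1+r^2}+r^2\sigma$, where $\sigma$ is the round metric on $\bS^{n-1}$. The coordinate spheres $S_r$ have normal $\nu=t\,\partial_r$. A tensor belongs to $C^{l,\beta}_\tau$ if its $C^{l,\beta}$ norm on unit balls is $O(t^{-\tau})$.

\begin{definition}
A \emph{hyperboloidal end of order $\tau>n/2$} is a closed subset $M_\infty\subset\inte M$, identified by a diffeomorphism with $\{r\geq r_0\}\subset\bH^n$, on which
\[
e=g-b\in C^{2,\beta}_\tau,\qquad \eta=K-g\in C^{1,\beta}_\tau .
\]
\end{definition}

We may assume that $\tau\leq n$. The phrase ``near infinity'' always refers to $M_\infty$.

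Let $\mathcal N=\{V:\mathrm{Hess}^bV=Vb\}$. It is spanned by the restrictions $V_{(0)}=t,V_{(1)},\dots,V_{(n)}$ of the Minkowski coordinates. We call $V\in\mathcal N$ \emph{causal} if $V\geq|\nabla V|$ and \emph{null} if $V=|\nabla V|>0$, and we write $V_\infty=\lim V/r\in C^\infty(\bS^{n-1})$. With all operations taken with respect to $b$, the \emph{mass functional} is
\begin{gather*}
\cH(V)=\lim_{r\to\infty}\int_{S_r}\bU_V(\nu),\\
\bU_V=V(\divg e-d\tr e)+\tr(e+2\eta)\,dV-(e+2\eta)(\nabla V,\cdot),
\end{gather*}
as in \cite{HJZ,HKLZ}.\footnote{The term $2\tr\eta\,dV$ is absent from the general formula displayed in \cite{Sakovich}, but it is accounted for in the formula given there for Wang's asymptotics.} The components $E,P_1,\dots,P_n$ of the \emph{mass vector} are the numbers $\cH(V_{(a)})/(2(n-1)|\bS^{n-1}|)$.

\subsection{The linearized constraints}

On the end we have $(\mu,J)=\cL(e,\eta)+O(r^{-2\tau})$, where $\cL=(\cL_0,\cL_1)$ is given by
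\[
2\cL_0=\divg\divg e-\Delta\tr e+(n-1)\tr(e+2\eta),\qquad \cL_1=\divg\eta-d\tr\eta .
\]
A direct computation gives
\begin{equation}\label{eqDivU}
\divg\bU_V=2\bigl(V\cL_0-\cL_1(\nabla V)\bigr).
\end{equation}
If the dominant energy condition holds and $V$ is causal, then $\divg\bU_V\geq-Cr^{1-2\tau}$, and this lower bound is integrable. Hence $\cH(V)$ exists in $(-\infty,\infty]$. If $E<\infty$, we apply this to $V$ and to $CV_{(0)}-V$ and find that $\divg\bU_V$ is integrable for all $V\in\mathcal N$. In particular $\vec P$ is finite, and $\cH$ transforms equivariantly when the chart is composed with an isometry of $\bH^n$.

Data satisfying the hypotheses of Theorem \ref{thMain} will be called \emph{admissible}. It is \emph{strictly admissible} if both the energy condition and the trapping condition are strict.

Fix $0<\tau_0<\min\{1,2\tau-n\}$ and a cutoff function $\psi$ supported in $\{r>r_0\}$ and equal to $1$ for $r\geq r_0+1$. Let $\mathring b=b-n\,\nu^\flat\otimes\nu^\flat$. For $m\in C^\infty(\bS^{n-1})$ define
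\[
w_m=\psi\,m\,r^{-n}\,\mathring b,\qquad w_*=\psi\,r^{-n-\tau_0}\Bigl(b-\frac{n+\tau_0}{\tau_0}\,\mathring b\Bigr).
\]
For a function $c$, the tangential part of $\divg(c\,\mathring b)$ is that of $dc$, and the normal part is $-(n-1)r^{-n}\nu(r^nc)$. Thus for $r\geq r_0+1$
\begin{equation}\label{eqModel}
\cL(0,w_m)=(0,r^{-n}dm)=O(r^{-n-1}),\qquad \cL(0,w_*)=\bigl(n(n-1)r^{-n-\tau_0},0\bigr).
\end{equation}
Adding $w_m$ to $K$ changes $\cH(V)$ by $2(n-1)\int_{\bS^{n-1}}mV_\infty$. Adding $w_*$ does not change $\cH$.

\subsection{Gluing and asymptotically Euclidean ends}

The following smoothing result is proven in Appendix \ref{appGlue}. Its hypothesis is a strict form of the crease condition of Kazaras, Khuri and Lin \cite{KKL}. See \cite{JW,EKM} for related constructions.

\begin{proposition}\label{propGlue}
Let $M^{in}$ and $M^{out}$ carry smooth data satisfying the strict dominant energy condition. Let $\Sigma$ be a union of boundary components of both, on which the induced metrics agree, with normal pointing from $M^{in}$ to $M^{out}$. Suppose that for some constant $\vartheta$ the functions $D_\pm=\theta^{in}_\pm-e^{\mp\vartheta}\theta^{out}_\pm$ satisfy
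\[
D_\pm>0,\qquad D_+D_->|\omega^{in}-\omega^{out}|^2 .
\]
Then $M^{in}\cup_\Sigma M^{out}$ carries smooth data which satisfies the strict dominant energy condition and agrees with the given data outside a compact neighborhood of $\Sigma$.
\end{proposition}

\begin{cor}\label{corFill}
Let $M^{out}$ be as above, with $\theta_+<0$ on $\Sigma$ or with $\theta_-<0$ on $\Sigma$. Let $(M^{in},g_0)$ be a compact manifold or a product half-cylinder with boundary isometric to $\Sigma$. Then the conclusion of Proposition \ref{propGlue} holds for a suitable tensor $K$ on $M^{in}$.
\end{cor}

\begin{proof}
Changing the sign of $K$ if necessary, assume that $\theta_+^{out}<0$. Put $K=-\lambda g_0$ on $M^{in}$. For a large constant $\lambda$ the strict dominant energy condition holds and $\theta_-^{in}>0$. As $\vartheta\to-\infty$ we have $D_+\to\infty$ and $D_-\to\theta_-^{in}$.
\end{proof}

Let $\delta$ be the Euclidean metric. We call a smooth end \emph{asymptotically Schwarzschildean with coefficient $\alpha$} if, for some $\epsilon>0$,
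\begin{equation}\label{eqAS}
g=(1+\alpha r^{2-n})\delta+O(r^{2-n-\epsilon}),\qquad K=O(r^{1-n}),
\end{equation}
with the corresponding decay of all derivatives. In Appendix \ref{appShield} we derive the following from \cite{BW2,CLZ}.

\begin{proposition}\label{propAE}
Let $(M,g,K)$ be smooth and complete, without boundary, and satisfy the strict dominant energy condition. If it has an asymptotically Schwarzschildean end with coefficient $\alpha$, then $\alpha\geq0$.
\end{proposition}

\section{Deformations and causal Killing fields}\label{secDeform}

Given a function $N>0$ and a vector field $X$, the associated \emph{Killing development} is the metric
\[
\mathbf g=-N^2dz^2+g_{ij}(dx^i+X^idz)(dx^j+X^jdz).
\]
It has the Killing field $\xi=\partial_z=Ne_0+X$, where $e_0$ is the future unit normal of $M=\{z=0\}$. We denote its connection by $\bar\nabla$ and its curvature by $\Rm$, and we let $F$ be the 2-form $\bar\nabla\xi^\flat$. Spacetime tensors along $M$ are measured with the Riemannian metric for which $e_0$ is a unit normal to $(M,g)$.

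\begin{proposition}\label{propAlt}
Let $(M,g,K)$ be admissible and let $V\in\mathcal N$ be null or zero. Then one of the following holds.
\begin{itemize}
\item[(a)] For all small $\eps>0$ there is strictly admissible data on $M$ with mass functional $\cH+\eps\cH'$. Here $\cH'$ is a fixed linear form, and $\cH'(V)<0$ if $V\neq0$.
\item[(b)] We have $V\neq0$, and there is a pair $(N,X)$ of class $C^2$ on $M$ such that $N\geq|X|$, $N>0$ on $\inte M$, and $X$ is normal to $\partial M$. Its Killing development induces $(g,K)$ on $\inte M$ and satisfies
\begin{equation}\label{eqDust}
\Ric=\mu N^{-2}\,\xi^\flat\otimes\xi^\flat,\qquad \Ric(\xi,\cdot)=0 .
\end{equation}
On the end,
\begin{equation}\label{eqDecay}
|N-V|+|X^\flat+dV|+|F|=O(Vt^{-\tau}),\qquad |\Rm|=O(t^{-\tau}).
\end{equation}
\end{itemize}
\end{proposition}

Null dust developments as in \eqref{eqDust} were first obtained for asymptotically Euclidean mass minimizers in \cite{HL2}, and the causality of $\xi$ in \cite{HH}. We use a separation argument, which gives both at once and requires no solvability theory for the constraint equations.

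\subsection{Setup}

We first provide room for deformations in the other ends.

\begin{lemma}\label{lemU}
There is a bounded smooth function $u$ on $M$ which vanishes near infinity, has $\nu(u)<0$ on $\partial M$, and satisfies
\begin{equation}\label{eqU}
-\Delta u>|K(\nabla u,\cdot)|+|du|^2
\end{equation}
outside the union of $M_\infty$ and a compact set.
\end{lemma}

\begin{proof}
Exhaust $\inte M\setminus\{r\geq r_0+1\}$ by compact connected smooth domains $D_j$ whose interiors contain a fixed closed ball $B\subset M_\infty$. Choose a smooth $\phi_j$ on $D_j$ which is positive inside, vanishes on $\partial D_j$ and has no critical points outside $B$. To obtain it, take a Morse function and move its critical points into $B$ by a diffeomorphism. Extend $u_j=-e^{-A_j/\phi_j}$ by zero. If $A_j$ is large, then $u_j$ satisfies \eqref{eqU} on $\inte D_j\setminus B$.

Let $u=u_0+\sum_{j\geq1}\epsilon_ju_j$, where $u_0$ has compact support, $\nu(u_0)<0$ on $\partial M$, and the $\epsilon_j>0$ are so small that $\sum\epsilon_j\leq1$ and the series converges in $C^\infty_{loc}(M)$. Then \eqref{eqU} follows by convexity.
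\end{proof}

For a pair $(a,\zeta)$ of a function and a 1-form put $\Gamma(a,\zeta)=a-|\zeta|_g$. This is Lipschitz, positively homogeneous and superadditive. For a variation $(h,w)$ of $(g,K)$ let
\[
L(h,w)=\bigl(D\mu(h,w),\,DJ(h,w)-\tfrac12h(J^\sharp,\cdot)\bigr).
\]
The last term, introduced by Corvino and Huang \cite{CoH}, accounts for the dependence of $|J|_g$ on the metric. Choose a positive continuous function $\fm$ which, outside a compact set, equals $r^{-n-\tau_0}$ on $M_\infty$ and $-\Delta u-|K(\nabla u,\cdot)|$ elsewhere. Set
\[
f_*=(n-1)\bigl(-\Delta u,K(\nabla u,\cdot)\bigr)+L(0,w_*).
\]
By \eqref{eqModel}, $\Gamma(f_*)\geq\fm$ outside a compact set.

Let $\mathcal Y$ be the Banach space of continuous pairs $f=(a,\zeta)$ with $|f|/\fm\in C_0(M)$, normed by $\sup|f|/\fm$. The set
\[
\mathcal O=\{f\in\mathcal Y:\ \inf\Gamma(f_*+f)/\fm>0\}
\]
is open, convex and nonempty. Let $\mathcal Z$ be the span of the following pairs:
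\begin{itemize}
\item[(i)] $L(h,w)$, where $h$ and $w$ are smooth with compact support, and $h$, $\nabla h$ and $w|_{T\partial M}$ vanish on $\partial M$;
\item[(ii)] $L(0,w_m)$, where $\int_{\bS^{n-1}}mV_\infty=0$;
\item[(iii)] $\lambda\cdot(\mu,J)$, where $\lambda$ is a continuous function with compact support.
\end{itemize}
By \eqref{eqModel}, $L(0,w_m)=O(r^{-n-1})$ for every $m$, so $\mathcal Z\subset\mathcal Y$. Proposition \ref{propAlt} follows from the next three lemmas.

\subsection{The deformation}

\begin{lemma}
If $\mathcal Z$ meets $\mathcal O$, then (a) holds.
\end{lemma}

\begin{proof}
Let $f=L(h,w)+\lambda\cdot(\mu,J)\in\mathcal Z\cap\mathcal O$. If $V\neq0$, add to $w$ a small positive multiple of $w_{-V_\infty}$, so that $f$ remains in $\mathcal O$. Define
\[
g_\eps=e^{2\eps u}(g+\eps h),\qquad K_\eps=e^{\eps u}(K+\eps w+\eps w_*).
\]
This data is complete and its mass functional has the required form. Its boundary is strictly trapped by \eqref{eqConf} and (i). Moreover,
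\[
e^{2\eps u}\bigl(\mu_\eps-|J_\eps|_{g_\eps}\bigr)\geq\Gamma\bigl((\mu,J)+\eps f_*+\eps L(h,w)\bigr)-C\eps^2\fm .
\]
On compact sets this is Taylor's formula. Near infinity only $K$ changes, and the remainder is $O(\eps^2r^{-2n})$. On the rest of $M$ the change is conformal, and we use \eqref{eqConf} and $|du|^2\leq\fm$. For small $\eps$ the first term on the right is at least $(1-\eps\lambda)\Gamma(\mu,J)+\eps\Gamma(f_*+f)\geq c\eps\fm$ with $c>0$. So the energy condition is strict.
\end{proof}

\subsection{The Killing field}

From now on suppose that $\mathcal Z\cap\mathcal O=\emptyset$. By the Hahn--Banach theorem there is a continuous functional on $\mathcal Y$ which vanishes on $\mathcal Z$ and is positive on $\mathcal O$. It has the form $(a,\zeta)\mapsto\int(Na+\zeta(X))$ for a nonzero pair $(N,X)$ of Radon measures. Adding a compactly supported pair with $\Gamma\geq0$ preserves $\mathcal O$, and therefore $N\geq|X|$.

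\begin{lemma}\label{lemKID}
The pair $(N,X)$ is of class $C^2$ on $M$, $N>0$ on $\inte M$, and $X$ is normal to $\partial M$. The Killing development induces $(g,K)$ and satisfies \eqref{eqDust}.
\end{lemma}

\begin{proof}
Let $\varrho$ be a smooth defining function of $\partial M$, $g_0$ a smooth metric, $\varphi\in C_c^\infty(M)$, and $\chi\in C_c^\infty(\bR)$ equal to $1$ near $0$. The pairs $L(\varphi\varrho^2\chi(j\varrho)g_0,0)$ are uniformly bounded and their supports shrink to $\partial M$ as $j\to\infty$. On $\partial M$ they equal $(c\varphi,0)$ for a fixed function $c<0$. Hence $N$, and so also $X$, gives no mass to $\partial M$.

Testing with $L(0,w)$ in the interior gives $(\tr S)g-S=0$ for $S=NK+\mathrm{Sym}\nabla X^\flat$. Thus
\begin{equation}\label{eqKill}
\mathrm{Sym}\nabla X^\flat=-NK .
\end{equation}
Testing with $L(h,0)$ expresses $\mathrm{Hess}\,N-(\Delta N)g$, and hence $\mathrm{Hess}\,N$, through terms of lower order. Together with the derivatives of \eqref{eqKill}, this shows that in local coordinates every second derivative of $U=(N,X)$ has the form
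\[
\partial^2U=\partial(a_1U)+a_0U,\qquad a_1\in C^{1,\beta},\quad a_0\in C^{0,\beta}.
\]
Taking the coordinate trace and bootstrapping, we get $U\in C^{2,\beta}_{loc}(\inte M)$. The same equations form a linear ODE for $(U,\partial U)$ along curves, so $U$ is $C^2$ up to the boundary. At an interior zero of $N$, the inequality $N\geq|X|$ would force $U=\partial U=0$ and thus $U\equiv0$. Hence $N>0$ on $\inte M$.

By \eqref{eqKill}, for every $w$ and every compact domain $\Omega$ with outer normal $\mathbf n$,
\begin{equation}\label{eqParts}
\int_\Omega\bigl\langle(N,X),L(0,w)\bigr\rangle=\int_{\partial\Omega}\bigl(w-(\tr w)g\bigr)(X,\mathbf n).
\end{equation}
Taking $w=\zeta\otimes d\varrho+d\varrho\otimes\zeta$ with an arbitrary compactly supported 1-form $\zeta$ shows that $X$ is normal to $\partial M$.

Equation \eqref{eqKill} says that the Killing development induces $K$. Its Einstein tensor therefore satisfies $\mathbf G(e_0,e_0)=\mu$ and $\mathbf G(e_0,\cdot)|_{TM}=J$. By (iii) we have $N\mu+J(X)=0$. So at each point either $\mu=0$ and $J=0$, or $|X|=N$ and $J=-\mu X^\flat/N$.

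To find the remaining components of $\mathbf G$, fix $(N,X)$ and consider compactly supported variations of $\int(N\mu+J(X))\,d\mathrm{vol}_g$. For each metric this functional is critical in $K$ when \eqref{eqKill} holds. Up to boundary terms, the critical value is
\[
\tfrac12\int N\bigl(\scal^g+|K|^2-(\tr K)^2\bigr)=\tfrac12\int N\,\scal^{\mathbf g},
\]
the Einstein--Hilbert action of the development. The variation of the volume form does not contribute, since $N\mu+J(X)=0$. Hence
\[
\int\bigl(N\,D\mu(h,0)+DJ(h,0)(X)\bigr)=-\tfrac12\int N\langle\mathbf G|_{TM},h\rangle .
\]
By (i) the left side equals $\frac12\int h(J^\sharp,X)$. Thus $\mathbf G|_{TM}=\mu N^{-2}X^\flat\otimes X^\flat$. Altogether $\mathbf G=\mu N^{-2}\xi^\flat\otimes\xi^\flat$ and $\mu\langle\xi,\xi\rangle=0$, which gives \eqref{eqDust}.
\end{proof}

\subsection{Asymptotics of the Killing field}

\begin{lemma}
We have $V\neq0$, and \eqref{eqDecay} holds after multiplying $(N,X)$ by a positive constant.
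\end{lemma}

\begin{proof}
The Gauss and Codazzi equations and \eqref{eqDust} determine all components of $\Rm$, and give $|\Rm|=O(t^{-\tau})$. As $\xi$ is a Killing field, $\bar\nabla F$ is a contraction of $\Rm\otimes\xi$. Hence the pair $\Xi=(\xi^\flat,F)$ satisfies
\begin{equation}\label{eqTransport}
|D^0\Xi|\leq Ct^{-\tau}|\Xi|,\qquad D^0_Y\Xi=\bigl(\bar\nabla^0_Y\xi^\flat-F(Y,\cdot),\,\bar\nabla^0_YF\bigr),
\end{equation}
where $\bar\nabla^0$ is the Minkowski connection on $\bR e_0\oplus T\bH^n$. The $D^0$-parallel sections are the 1-jets of Minkowski Killing fields. Among them is the translation $\Xi_V$, with $N=V$, $X=-\nabla V$ and $F=0$.

Consider a $b$-geodesic with arclength $s$, unit tangent $v$ and parallel normal frame $e_A$. With $\ell_\pm=e_0\pm v$, the equation $D^0_v\Xi=0$ reads
\begin{gather*}
\xi^\flat(\ell_\pm)'=\pm\xi^\flat(\ell_\pm)+F(v,\ell_\pm),\qquad \xi^\flat(e_A)'=F(v,e_A),\\
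F(\ell_\pm,e_A)'=\pm F(\ell_\pm,e_A),
\end{gather*}
and the other components of $F$ are constant. This system has constant coefficients and is diagonalizable with eigenvalues $0$ and $\pm1$. Let $\pi_v$ be the spectral projection for the eigenvalue $1$. An element of its range is determined by $(N,X)$, and has $X=-Nv+Y$ with $Y\perp v$.

\smallskip
\emph{Step 1: the leading term.} By \eqref{eqTransport} and Gronwall's inequality, $\Xi/r$ converges uniformly along radial geodesics to a limit in the range of $\pi_\nu$. So $N/r\to a$ and $X/r\to-a\nu+Y$ for a continuous function $a$ and a vector field $Y$ on $\bS^{n-1}$. Since $N\geq|X|$ we have $Y=0$. Applying \eqref{eqParts} to the tensors in (ii) gives $\int am=0$ whenever $\int mV_\infty=0$. Hence $a=cV_\infty$ for a constant $c\geq0$, and $\Upsilon=\Xi-c\,\Xi_V$ is $o(r)$.

\smallskip
\emph{Step 2: the error term.} Let $p\in M_\infty$ and let $\mathcal V_p$ be the hemisphere of unit vectors $v$ at $p$ with $dr(v)\geq0$. Suppose that $\pi_v$ annihilates a given 1-jet at $p$ for all $v\in\mathcal V_p$. The corresponding Killing field $x\mapsto x_0+\Lambda x$ is then $o(r)$ along an open set of rays. This means that $\langle x_0,\ell\rangle=0$ and $\Lambda\ell\in\bR\ell$ for an open set of null vectors $\ell$, so $x_0=0$ and $\Lambda=0$. By homogeneity of $\bH^n$ it follows that $|\Upsilon(p)|\leq C\sup_{v\in\mathcal V_p}|\pi_v\Upsilon(p)|$ with $C$ independent of $p$.

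Along the ray $\gamma_v$ with $v\in\mathcal V_p$ we have $\frac12t(p)e^s\leq t\leq t(p)e^s$ and $V\leq V(p)e^s$. Since $e^{-s}\Upsilon\to0$, integrating the derivative of $e^{-s}\pi_v\Upsilon$ gives
\[
|\Upsilon(p)|\leq C\sup_{v\in\mathcal V_p}\int_0^\infty e^{-s}\,t^{-\tau}\bigl(cV+|\Upsilon|\bigr)(\gamma_v(s))\,ds .
\]
Therefore a bound $\Upsilon=O(cVt^{-\tau}+t^\kappa)$ with $\kappa\leq1$ improves to the same bound with $\kappa-\tau$ in place of $\kappa$. Starting from $\kappa=1$ we obtain
\[
\Upsilon=O(cVt^{-\tau}+t^{1-3\tau}).
\]

If $cV\equiv0$, then $\Xi=o(r^{-1})$. This is impossible, since by Gronwall's inequality a nonzero solution of \eqref{eqTransport} decays no faster than $r^{-1}$ along a radial geodesic. So $V$ is null and we may take $c=1$. A null $V$ is bounded below by a positive multiple of $t^{-1}$, and $\tau>1$. Hence $t^{1-3\tau}=O(Vt^{-\tau})$, which proves \eqref{eqDecay}.
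\end{proof}

\section{Replacing the hyperboloidal end}\label{secReplace}

We first simplify the asymptotics, in the spirit of the density theorem of Dahl and Sakovich \cite{DS}. Let $\mathring LY$ be the trace-free part of the Lie derivative of $b$ along $Y$. By \cite[Theorem C and Proposition G]{Lee}, on $\bH^n$ the operator
\begin{equation}\label{eqLee}
\divg\mathring L:C^{2,\beta}_s\to C^{0,\beta}_s\quad\text{is an isomorphism for }-1<s<n .
\end{equation}

\begin{proposition}\label{propNormal}
Let $(M,g,K)$ be strictly admissible. Then $M$ carries smooth strictly admissible data with energy arbitrarily close to $E$, for which $g=b$ near infinity and
\begin{equation}\label{eqNormal}
r^n\tr_{S_r}\eta\to m,\qquad r^{n-1}\bigl|\eta(\nu,\cdot)|_{TS_r}\bigr|\to0
\end{equation}
uniformly, where $m$ is continuous. The energy of this data is $\frac1{n-1}\fint_{\bS^{n-1}}m$.
\end{proposition}

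\begin{proof}
Put $\tau'=(n+\tau_0)/2<\tau$. Let $\chi=\chi_1(r/R)$, where the cutoff function $\chi_1$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The commutator
\[
(f_0,f_1)=\cL(\chi e,\chi\eta)-\chi\cL(e,\eta)
\]
is supported in $\{R\leq r\leq2R\}$ and is $O(R^{\tau'-\tau})$ in $C^{1,\beta}_{\tau'}$. Set $a=-f_0/(n(n-1))$, and use \eqref{eqLee} to solve $\divg\mathring LY=(n-1)da-f_1$. Then $k=ab+\mathring LY$ satisfies $\cL(0,k)=-(f_0,f_1)$ and is $O(R^{\tau'-\tau})$ in $C^{1,\beta}_{\tau'}$. Define new data on the end by
\[
e'=\chi e,\qquad \eta'=\chi\eta+\psi k+\eps w_* .
\]
Comparing the quadratic remainders and using \eqref{eqModel}, we find for $r\geq r_0+1$ that
\[
\mu'-|J'|_{g'}\geq\chi(\mu-|J|_g)+\bigl(n(n-1)\eps-C\eps r^{-\tau'}-CR^{\tau'-\tau}\bigr)r^{-n-\tau_0},
\]
where $C$ is independent of $R$ and of $\eps\leq1$. Fix $r_1>r_0+1$ with $Cr_1^{-\tau'}\leq1$. On $\{r_0\leq r\leq r_1\}$ the new data is close to the old data. So the energy condition is strict everywhere if we first choose $\eps$ small and then $R$ large. By \eqref{eqDivU}, the change in $\cH(V_{(0)})$ is $\int(\chi-1)\divg\bU_{V_{(0)}}+O(R^{\tau'-\tau})$, which tends to zero.

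For $r>2R$ the data is smooth, $g'=b$, and $k$ is free of trace and divergence. Fix $s\in(n-1,n)$. By \eqref{eqLee} we have $k=O(r^{-s})$, which gives the second limit in \eqref{eqNormal}. Cut off $Y$ so that it vanishes for $r\leq3R$. Its image under $\divg\mathring L$ is then smooth with compact support. Applying \eqref{eqLee} to difference quotients along rotations shows that the Lie derivatives of $k$ along rotations are also $O(r^{-s})$. The normal component of $\divg k=0$ now gives
\[
\nu\bigl(r^nk(\nu,\nu)\bigr)=-r^n\divg_{S_r}\bigl(k(\nu,\cdot)|_{TS_r}\bigr)=O(r^{n-1-s}).
\]
So $r^n\tr_{S_r}k=-r^nk(\nu,\nu)$ converges uniformly. The tensor $w_*$ does not contribute to the limits in \eqref{eqNormal}, and the formula for the energy follows from the definition of $\bU_V$.

Finally, strict admissibility is preserved by sufficiently fine $C^2\times C^1$ approximation, so we may smooth the data outside $\{r\geq3R\}$.
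\end{proof}

\begin{proposition}\label{propReplace}
Suppose that the data obtained in Proposition \ref{propNormal} has negative energy. Then its end can be replaced by an asymptotically Schwarzschildean end with $\alpha<0$, preserving smoothness and the strict dominant energy condition.
\end{proposition}

\begin{proof}
Choose $\kappa>0$ and a smooth $\tilde m$ with $|\tilde m-m|<\kappa/4$ and $\fint\tilde m+3\kappa<0$. Cut the end along $S_\rho$ and rescale the remaining data by $(g,K)\mapsto(\rho^{-2}g,\rho^{-1}K)$. This is $M^{in}$, and $S_\rho$ has become the unit round sphere. Put $\eps=\rho^{2-n}$ and $e^s=\rho+\sqrt{1+\rho^2}$. For the rescaled hyperboloid $\theta_\pm=(n-1)e^{\pm s}$. Hence by \eqref{eqNormal}, as $\rho\to\infty$,
\[
e^{-s}\theta_+^{in}=n-1+o(\eps),\quad e^s\theta_-^{in}=n-1-2\eps m+o(\eps),\quad \omega^{in}=o(\eps).
\]

Let $v$ be the solution on $[1,\infty)\times\bS^{n-1}$ of the heat equation
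\[
(n-1)r\partial_rv=\Delta^\sigma v+\kappa r^{-1/2},\qquad (n-1)v|_{r=1}=\tilde m+\kappa .
\]
Then $v=v_\infty+O(r^{-1/2})$, with corresponding bounds on all derivatives, where $(n-1)v_\infty=\fint\tilde m+3\kappa<0$. On $M^{out}=\{r\geq1\}\subset\bR^n$ define
\[
g=U^2dr^2+r^2\sigma,\quad U=1+\eps r^{2-n}v,\quad K=\eps\tilde m\,r^{1-n}\Bigl(\frac\delta{n-1}-dr^2\Bigr).
\]
The tensor $K-(\tr^\delta K)\delta=-\eps\tilde m\,r^{1-n}dr^2$ has zero Euclidean divergence, and
\[
\scal^g=-\frac{2\Delta^\sigma U}{r^2U}+\frac{2(n-1)\partial_rU}{rU^3}+\frac{(n-1)(n-2)}{r^2}(1-U^{-2}).
\]
Therefore $\mu=\eps\kappa r^{-n-1/2}+O(\eps^2r^{2-2n})$ and $J=O(\eps^2r^{2-2n})$. Since $n\geq3$, the energy condition is strict for small $\eps$. The substitution $r=\bar r(1+\frac\alpha2\bar r^{2-n})$ with $\alpha=2\eps v_\infty/(n-2)<0$ brings the data into the form \eqref{eqAS}.

On $\{r=1\}$ we have $\omega^{out}=0$ and
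\[
\theta_+^{out}=n-1-\eps\kappa+O(\eps^2),\qquad \theta_-^{out}=n-1-\eps(2\tilde m+\kappa)+O(\eps^2).
\]
With $\vartheta=-s$ we get $e^{\mp s}D_\pm\geq\eps\kappa/4$ for large $\rho$. So Proposition \ref{propGlue} applies.
\end{proof}

\section{The positive mass inequality}\label{secPositivity}

\begin{theorem}\label{thPositivity}
For admissible data, $\cH(V)\geq0$ for every causal $V$. Equivalently, $E\geq|\vec P|$.
\end{theorem}

\begin{proof}
Suppose that $E<0$. By Proposition \ref{propAlt} with $V=0$ we may assume that the data is strictly admissible. Apply Propositions \ref{propNormal} and \ref{propReplace}, and attach a half-cylinder to each boundary component by Corollary \ref{corFill}. The resulting data contradicts Proposition \ref{propAE}. Thus $E\geq0$.

The same holds after composing the chart with any isometry $\mathcal I$ of $\bH^n$, so $\cH(V_{(0)}\circ\mathcal I)\geq0$. The positive multiples of these functions are dense in the causal cone.
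\end{proof}

\section{The length of the Killing field}\label{secLength}

In this section and the next we assume that $E=|\vec P|$. After a rotation, $\cH(V)=0$ for the null function $V=V_{(0)}+V_{(n)}$. Theorem \ref{thPositivity} rules out alternative (a) of Proposition \ref{propAlt}, so we have a Killing field $\xi$ as in (b). We will use horospherical coordinates $(V,y)\in(0,\infty)\times\bR^{n-1}$, in which
\[
b=V^{-2}dV^2+V^2|dy|^2,\qquad 2t=V+V^{-1}+V|y|^2 .
\]

Let $W=N^2-|X|^2\geq0$. Along $M$ decompose $F$ into
\begin{equation}\label{eqEB}
\cE=F(\cdot,e_0)=-dN-K(X,\cdot),\qquad \cB=F|_{TM}=\nabla X^\flat+NK=\tfrac12dX^\flat ,
\end{equation}
and write $|\cB|^2=\cB_{ij}\cB^{ij}$. Define
\[
\mathsf a=Ng^{-1}-N^{-1}X\otimes X\geq0,\qquad \cP\chi=\divg(\mathsf a\,d\chi)-4\langle\cE,d\chi\rangle .
\]
The next lemma rearranges the Bochner identity for $W$ that is also the starting point of \cite{HH}.

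\begin{lemma}\label{lemW}
For every nonnegative $\chi\in C^2_c(\inte M)$,
\begin{equation}\label{eqSuper}
\int_MW\,\cP\chi\leq0 .
\end{equation}
On any open subset of $\inte M$ where $W=0$, the distribution $X^\perp$ is integrable. There $Z=\cE^\sharp/N$ is tangent to the leaves $\Sigma$, and
\begin{equation}\label{eqZ}
\cB=-Z^\flat\wedge X^\flat,\qquad \divg_\Sigma Z=2|Z|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\Ric(\xi,\cdot)=0$, the form $F$ is coclosed and $\Box W=-2F_{\alpha\beta}F^{\alpha\beta}$. In terms of the initial data,
\[
\divg\cE=0,\qquad \divg(\mathsf a\,dW)=N\Box W=4N|\cE|^2-2N|\cB|^2 .
\]
We also have $dW=-2(N\cE+\cB(\cdot,X))$. Combining these identities gives
\begin{equation}\label{eqW}
-N\divg(\mathsf a\,dW+4W\cE^\sharp)=|dW|^2+2N^2|\cB|^2-4|\cB(\cdot,X)|^2 .
\end{equation}
As $\cB$ is skew, $2|\cB(\cdot,X)|^2\leq|X|^2|\cB|^2$. So the right side is nonnegative, and \eqref{eqSuper} follows by integration by parts.

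If $W=0$ on an open set, then \eqref{eqW} shows that $\cB$ vanishes on $X^\perp\times X^\perp$, which is the Frobenius condition. From $N\cE=-\cB(\cdot,X)$ we get $Z\perp X$ and the formula for $\cB$. With the unit normal $\mathbf n=X/N$,
\begin{align*}
0=\divg(NZ)&=N\divg_\Sigma Z+Z(N)-N\langle Z,\nabla_{\mathbf n}\mathbf n\rangle\\
&=N\divg_\Sigma Z+dX^\flat(Z,\mathbf n)=N\divg_\Sigma Z-2N|Z|^2 .\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{propFar}
If $\lambda$ is large, then $W=0$ on the open subset $\mathcal F=\{t>\lambda V^{n+3}\}$ of the end.
\end{proposition}

The set $\mathcal F$ contains a horoball $\{V<c_0\}$. It also contains the part of each slab $\{V\leq c\}$ where $|y|$ is large.

\begin{proof}
Since $V\geq1/(2t)$, the set $\mathcal F$ lies arbitrarily far out in the end when $\lambda$ is large. For $N=V$ and $X=-\nabla V$ on the hyperboloid, $\mathsf a$ and $\cP$ become
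\[
\mathsf a_0=V^{-1}\sum_A\partial_{y^A}\otimes\partial_{y^A},\qquad \cP_0=V^{-1}\Delta_y .
\]
By \eqref{eqDecay} and \eqref{eqEB}, the tensors $\mathsf a-\mathsf a_0$, $\nabla(\mathsf a-\mathsf a_0)$ and $\cE$ are $O(Vt^{-\tau})$.

Let $\phi=t-\lambda V^{n+3}$. On $\mathcal F$ the first two derivatives of $\phi$ and of $t$ are bounded by $Ct$, with $C$ independent of $\lambda$. As $\tau>3/2$, we also have $Vt^{1-\tau}\leq\lambda^{-1/(n+3)}$ there. Now $\cP_0\phi=\cP_0t=n-1$ and $\mathsf a_0(d\phi,d\phi)=\mathsf a_0(dt,dt)=V|y|^2\leq2t$. So for large $\lambda$ we have on $\mathcal F$
\begin{equation}\label{eqPhi}
\cP\phi\geq1,\qquad |\cP t|\leq C,\qquad \mathsf a(d\phi,d\phi)+\mathsf a(dt,dt)\leq Ct .
\end{equation}

Let $q(s)=s-\arctan s$ for $s\geq0$ and $q(s)=0$ for $s\leq0$. This is a convex $C^2$ function with $0\leq q'\leq1$. Hence
\[
\cP(q(\phi))=q'(\phi)\cP\phi+q''(\phi)\,\mathsf a(d\phi,d\phi)>0\quad\text{on }\mathcal F .
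\]
Use $\chi=q(\phi)\chi_1(t/R)$ in \eqref{eqSuper}, with $\chi_1$ as in Section \ref{secReplace}. By \eqref{eqPhi} and $q(\phi)\leq t$, the terms containing derivatives of $\chi_1$ are bounded independently of $R$. They are supported in $\mathcal F\cap\{R\leq t\leq2R\}$, where $W\leq CV^2R^{-\tau}$, $V\leq CR^{1/(n+3)}$ and $|y|^2\leq4R/V$. The volume element of $b$ is $V^{n-2}dV\,dy$. Thus
\begin{align*}
\int W\chi_1(t/R)\,\cP(q(\phi))&\leq CR^{-\tau}\int_0^{CR^{1/(n+3)}}V^n(R/V)^{(n-1)/2}\,dV\\
&\leq CR^{n/2-\tau}.
\end{align*}
Letting $R\to\infty$ gives $W=0$ on $\mathcal F$.
\end{proof}

\section{Rigidity}\label{secRigidity}

\subsection{Fronts}

For large $t$, \eqref{eqDecay} shows that $X^\perp$ is transverse to $\partial_V$ and that on $X^\perp$
\begin{equation}\label{eqSlope}
|d\log V|\leq Ct^{-\tau}V|dy| .
\end{equation}
We can therefore lift curves in the $y$-plane to curves tangent to $X^\perp$. Integrating \eqref{eqSlope} gives two facts.
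\begin{itemize}
\item[(L1)] If $c$ is sufficiently small or sufficiently large, then the lift of any ray which starts in $\{|\log(V/c)|\leq\frac12\}$ remains in $\{|\log(V/c)|\leq1\}$. Indeed, $\log V$ varies by at most $Cc^{1/2}(c+c^{-1})^{1/2-\tau}$.
\item[(L2)] If the initial value of $V$ lies in a compact subset of $(0,\infty)$ and $\rho$ is large, then $\log V$ varies by $O(\rho^{1-2\tau})$ along the lift of a radial ray in $\{|y|\geq\rho\}$, and along the lift of a great circle in $\{|y|=\rho\}$.
\end{itemize}

\begin{definition}
A \emph{front of height $c\in(0,\infty)$} is a properly embedded hypersurface $\Sigma\subset M$, diffeomorphic to $\bR^{n-1}$, along which $X$ is nonzero and normal, and which outside a compact set is a graph $V=v(y)$ with $v\to c$ as $|y|\to\infty$.
\end{definition}

A front is of class $C^3$ and complete, and its metric is asymptotic to $c^2|dy|^2$. Two integral hypersurfaces of $X^\perp$ that meet agree near the common point. In particular, fronts of different heights are disjoint. Let $\Psi_s$ be the flow of $T=-X/N^2$.

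The following lemma is analogous to the analysis of wave fronts in \cite{HZ,HJZ,HH}.

\begin{lemma}\label{lemOpen}
Let $\Sigma\subset\inte M$ be a front of height $c$, and suppose that $W=0$ near $\Sigma$. Then for small $|s|$ the set $\Psi_s(\Sigma)$ is a front of height $c+s$ in $\inte M$. It is isometric to $\bR^{n-1}$, and $W$, $F$ and $\Rm$ vanish on it.
\end{lemma}

\begin{proof}
\emph{Step 1: the foliation.} By Lemma \ref{lemW}, $X^\perp$ is integrable near $\Sigma$ and on $\mathcal F$. Since $\Sigma$ is simply connected, a large compact part of it has a neighborhood which is foliated as a product. Extend the nearby plaques by lifting radial rays. By (L2) the lifts stay in $\mathcal F$, and the extended plaques are fronts. They fill an open set $U\cong\Sigma\times(-1,1)$ on which $W=0$.

On each of these fronts $Z=O(|y|^{-2\tau})$. As $2\tau>n-2$, integrating \eqref{eqZ} over the front gives $Z=0$. So $F=0$ on $U$, and $X^\flat=-du$ for a function $u$ that is constant on the fronts. Since $d(u-V)=O(|y|^{-2\tau})$ on $U$, we may normalize $u$ to be the height. We have $T(u)=1$, and $T$ is bounded near $\Sigma$. Hence $\Psi_s(\Sigma)=\{u=c+s\}$ for small $|s|$.

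\smallskip
\emph{Step 2: the fronts are flat.} Over $U$ the field $\xi$ is null and parallel, so $\Rm(\cdot,\cdot,\cdot,\xi)=0$. The second fundamental form of a front in the spacetime takes values in $\bR\xi$. By the Gauss equation the curvature of the front is the restriction of $\Rm$, and by \eqref{eqDust} its Ricci curvature vanishes. Its asymptotic volume ratio is one, so it is isometric to $\bR^{n-1}$ by the Bishop--Gromov theorem.

\smallskip
\emph{Step 3: the spacetime is flat.} Suppose that a connection on a bundle over $U$ is flat along the fronts. In a frame which is parallel along the fronts, its connection form is $\varpi\,du$. The curvature evaluated on $(Y,T)$, with $Y$ tangent to a front, is then $Y(\varpi)$.

Apply this first to the bundle $\xi^\perp/\bR\xi$, which we identify with the tangent bundle of the fronts. In a Cartesian frame $e_A$ on a front we obtain $\Rm(e_C,T,e_A,e_B)=\partial_C\varpi_{AB}$ for a 2-form $\varpi$. This form is closed by the first Bianchi identity and coclosed because $\Ric(T,e_B)=0$. So $\partial_C\varpi_{AB}$ is harmonic. It tends to zero by \eqref{eqDecay}, and therefore vanishes.

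By the symmetries of $\Rm$, the bundle $\bR e_0\oplus TM$ is now flat along the fronts. The same observation gives
\[
S_{AB}:=\Rm(e_A,T,T,e_B)=\partial_As_B
\]
for some functions $s_B$. The tensor $S$ is symmetric, $S=O(|y|^{-2\tau})$, and $\tr S=\Ric(T,T)=\mu N^{-2}\geq0$. Subtracting constants, we may assume that $s_B=O(|y|^{1-2\tau})$. Since $2\tau>n-1$, the divergence theorem gives $\int\tr S=0$, so $\tr S=0$. Thus $s_B$ is closed and coclosed, and $S$ is harmonic and vanishes. All components of $\Rm$ are now accounted for.
\end{proof}

\begin{lemma}\label{lemCont}
Let $\Sigma\subset\inte M$ be a front. If $W$ and $F$ vanish on a one-sided neighborhood of $\Sigma$, then $W=0$ near $\Sigma$.
\end{lemma}

\begin{proof}
Choose a compact ball $D\subset\Sigma$ with $\Sigma\setminus\inte D\subset\mathcal F$. Take a $C^3$ tubular neighborhood $D\times(-s_0,s_0)$, with second coordinate $s$, such that $W=0$ for $s\leq0$ and near $\partial D\times(-s_0,s_0)$.

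On $\Sigma$ we have $\cE=0$ and $\mathsf a\,ds=0$. The nonnegative function $\mathsf a(ds,ds)$ vanishes on $\Sigma$, so its differential vanishes there too. Hence $\cP s=0$ on $\Sigma$, and $|\cP s|\leq C_0|s|$.

Let $x$ be a $C^2$ function on $D$ without critical points, extended independently of $s$. Then $\mathsf a(dx,dx)>0$ on $D$. After decreasing $s_0$, the function $\varphi=e^{\Lambda x}$ satisfies $\cP\varphi\geq(C_0+1)\varphi$ for large $\Lambda$. Put $\phi=\eps\varphi-s$, where $\eps\varphi<s_0/2$. On $\{0\leq s<\eps\varphi\}$ we have $\cP\phi\geq\eps\varphi>0$.

With $q$ as in Proposition \ref{propFar}, cut off $q(\phi)$ in the region where $W=0$ and use the result as a test function in \eqref{eqSuper}. This gives $W=0$ on $\{s<\eps\varphi\}$.
\end{proof}

\subsection{Sweeping out the manifold}

\begin{proposition}\label{propSweep}
The manifold $M$ is diffeomorphic to $\bR^n$, and $\Rm=0$.
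\end{proposition}

\begin{proof}
Lift all rays issuing from a point where $V$ is small. By (L1) they stay in $\mathcal F$, where $X^\perp$ is integrable, so they form an entire graph. By (L2) this graph is a front. Denote it by $\Sigma_{c_1}$, where $c_1$ is its height. Let $I\ni c_1$ be the maximal open subinterval of $(0,\infty)$ such that $\Sigma_c=\Psi_{c-c_1}(\Sigma_{c_1})$ is defined and has all the properties stated in Lemma \ref{lemOpen} for $c\in I$. The flow identifies $\Sigma_{c_1}\times I$ with an open set $U\subset\inte M$.

\smallskip
\emph{Step 1: uniform control.} Let $c\in I$ range over a compact subset of $(0,\infty)$. By (L2), each $\Sigma_c$ contains a graph over $\{|y|\geq\rho\}$ on which $V/c$ is close to $1$, with $\rho$ independent of $c$. The rest of $\Sigma_c\cong\bR^{n-1}$ is a compact Euclidean domain whose boundary has bounded diameter. So the domain itself has bounded diameter. Since $M$ is complete, all these domains lie in one compact set. On $U$ we have $|d\log N|\leq|K|$ by \eqref{eqEB}. Hence $N$ is bounded away from zero on these fronts, and $T$ is bounded.

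\smallskip
\emph{Step 2: $I=(0,\infty)$.} Suppose that $c_*\in(0,\infty)$ is an endpoint of $I$. By Step 1 and completeness, the flow extends to time $c_*-c_1$. It moves points by a bounded distance and yields a front $\Sigma_{c_*}$ of height $c_*$.

If $\Sigma_{c_*}$ met $\partial M$, then near a common point both would be integral hypersurfaces of $X^\perp$, since $X$ is normal to $\partial M$. The intersection would be open and closed in $\Sigma_{c_*}$. This is impossible because $\partial M$ is compact. So $\Sigma_{c_*}\subset\inte M$. Lemmas \ref{lemCont} and \ref{lemOpen} then extend $I$ beyond $c_*$, a contradiction.

\smallskip
\emph{Step 3: $U=M$.} By Step 1 the map $\Sigma_{c_1}\times I\to M$ is proper over compact subintervals of $I$. If $c$ is very small or very large, lift all rays from a distant point of $\Sigma_c$. By (L1) they form an entire graph in $\{|\log(V/c)|\leq1\}$. This graph is open and closed in $\Sigma_c$, so it equals $\Sigma_c$. Thus the fronts leave every compact set as $c\to0$ or $c\to\infty$. It follows that $U$ is closed as well as open.
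\end{proof}

\begin{proof}[Proof of Theorem \ref{thMain}]
The inequality is Theorem \ref{thPositivity}. Suppose that $E=|\vec P|$. By Proposition \ref{propSweep}, $M$ is simply connected and $(g,K)$ satisfies the Gauss and Codazzi equations of Minkowski spacetime. So there is an isometric immersion $M\to\bR^{n,1}$ with second fundamental form $K$. Its projection to $\bR^n$ does not decrease lengths. By completeness this projection is a covering, hence a diffeomorphism, and the image is an entire graph.

It remains to show that $\cH=0$ for every slice of Minkowski spacetime with a hyperboloidal end. We argue as in \cite{Herzlich}. The tensor
\[
\mathcal G=\mathrm{Ric}^g+(\tr K)K-K^2-\mu g
\]
vanishes for such a slice by the Gauss equation. Let $\mathcal G'$ be its linearization at the hyperboloid. For all $(e,\eta)$ we have $\tr\mathcal G'=-(n-2)\cL_0$ and, by the contracted Bianchi identity, $\divg\mathcal G'=(n-2)\cL_1$. By \eqref{eqDivU}, the 1-forms $\bU_V$ and $-\frac2{n-2}\mathcal G'(\nabla V,\cdot)$ have the same divergence. Cutting off $(e,\eta)$ inside $S_r$, we see that they have the same flux through $S_r$. For our slice $\mathcal G'(e,\eta)=O(r^{-2\tau})$, so this flux is $O(r^{n-2\tau})$ and tends to zero.
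\end{proof}

\appendix

\section{Proof of Proposition \ref{propGlue}}\label{appGlue}

In Gaussian coordinates write $g=ds^2+\gamma_s$ and $K=\kappa\,ds^2+2\,\omega\,ds+\Pi$. Let $A=\frac12\partial_s\gamma$, so that $\theta_\pm=\tr_\gamma(A\pm\Pi)$. Then
\begin{equation}\label{eqCollar}
\mu\pm J(\partial_s)=-\partial_s\theta_\pm\pm\kappa\theta_\pm+\cdots,\qquad J|_{T\Sigma}=\partial_s\omega-d_\Sigma\kappa+\cdots,
\end{equation}
where the omitted terms involve only $\gamma$, $A$, $\Pi$, $\omega$ and their derivatives along $\Sigma$.

Let $\gamma$ be the common metric on $\Sigma$. Choose smooth paths $A(x)$, $\Pi(x)$, $\omega(x)$, $0\leq x\leq1$, from the inner to the outer boundary values, such that $\omega$ is affine in $x$ and
\[
\tr_\gamma\bigl(A(x)\pm\Pi(x)\bigr)=e^{\pm\vartheta x}\bigl(\theta^{in}_\pm-xD_\pm\bigr).
\]
Insert between the two manifolds the collar $\Sigma\times[0,\eps]$, with $x=s/\eps$ and
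\[
\gamma_s=\gamma+2\eps\int_0^xA,\qquad K=\frac\vartheta\eps\,ds^2+2\,\omega(x)\,ds+\Pi(x).
\]
By \eqref{eqCollar},
\[
\eps\bigl(\mu\pm J(\partial_s)\bigr)=e^{\pm\vartheta x}D_\pm+O(\eps),\qquad \eps J|_{T\Sigma}=\omega^{out}-\omega^{in}+O(\eps).
\]
So the energy condition is strict on the collar for small $\eps$. To match the metric at $s=\eps$, add $\gamma_\eps-\gamma$, multiplied by a fixed cutoff function, to the metric of $M^{out}$. This change is $O(\eps)$ in $C^2$ and preserves the strict energy condition.

The resulting data is piecewise smooth in $s$. The quantities $\gamma$, $A$, $\Pi$, $\omega$ and their derivatives along $\Sigma$ are continuous across the two junctions. By \eqref{eqCollar}, $(\mu,J)$ is affine in $\partial_sA$, $\partial_s\Pi$, $\partial_s\omega$, $\kappa$ and $d_\Sigma\kappa$, with continuous coefficients. Now mollify in $s$ near the junctions. The new $(\mu,J)$ differs by $o(1)$ from an average of nearby values of the old one. The energy condition is convex, so it remains strict. \qed

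\section{Proof of Proposition \ref{propAE}}\label{appShield}

Passing to the orientation cover, we may assume that $M$ is orientable. If $n=3$ then $M$ is spin. The ADM energy of the end is $\alpha/2$, and $\mu$ and $J$ are integrable on it. The claim follows from the theorem of Cecchini, Lesourd and Zeidler \cite{CLZ}: in a complete spin initial data set satisfying the dominant energy condition, each asymptotically Euclidean end has $E\geq|\vec P|$, whatever the other ends are.

For $n\geq4$ we use the following results of Brendle and Wang.

\begin{theorem}[\cite{BW2}]\label{thBW}
Let $(M,g,K)$ be smooth, without boundary, of dimension $n\geq4$. Suppose that the complement of a compact set is an end satisfying \eqref{eqAS}.
\begin{itemize}
\item[(i)] If $\mu>|J|_g$ everywhere, then $\alpha>0$.
\item[(ii)] There are a region $M_1=\{r>r_1\}$, a constant $C_1$ and a cutoff function $\zeta$, equal to $0$ on $M_1$ and to $1$ outside the end, which depend only on the end and have the following property. For each $\eps>0$ the Jang equation with right side $\eps\zeta^2f$ has a smooth solution $f$ with $|f|\leq C_1$ on $M_1$. The metric $\check g=g+df\otimes df$ satisfies \eqref{eqAS} with the same $\alpha$, and for a 1-form $\Xi=O(r^{3-2n})$,
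\[
\tfrac12\scal^{\check g}-|\Xi|^2_{\check g}+\divg^{\check g}\Xi\geq\mu-|J|_g-\eps f^2|d\zeta|_g^2-n\eps\zeta^2|f||K|_g .
\]
\end{itemize}
\end{theorem}

Part (i) is \cite[Theorem 1.1]{BW2}. Part (ii) is established in \cite[Sections 2.1, 2.3 and 2.4]{BW2}, by arguments which do not use the energy condition. We combine it with the shielding principle of \cite{LUY}, in the form used in \cite{BW2,Tsang}.

Suppose that $\alpha<0$. Choose a smooth $Q$ with $0<2Q\leq\mu-|J|_g$ which decays rapidly in the end, together with its derivatives. By completeness, $Q\geq q_0>0$ at all points outside $M_1$ within distance $3$ of $M_1$. Let $L$ be a large number, depending only on $q_0$ and $n$, to be fixed below.

Let $\Omega$ be a smooth domain containing the $(L+4)$-neighborhood of $M_1$, with $\Omega\setminus M_1$ precompact. Its boundary bounds a compact orientable manifold, namely a copy of $\Omega$ in which the end is replaced by a ball. Attach this manifold to $\Omega$, extend $(g,K)$ arbitrarily, and apply (ii).

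From now on we use the metric $\check g$, and $d_1$ denotes the distance to $M_1$. Since $\check g\geq g$ and $|df|_{\check g}\leq1$, the set $\{d_1\leq L+3\}$ lies in $\Omega$ and $|f|\leq C_1+L+3$ on it. For small $\eps$ the right side in (ii) is at least $Q$ there. Choose a smooth $\varrho\geq0$ with $\varrho=0$ on $M_1$, $|\varrho-d_1|\leq1$ and $|d\varrho|\leq2$. Pick regular values $\ell\in(L,L+1)$ and $\ell'\in(L+1,L+2)$, and let $\Omega'$ be the component of $\{\varrho<\ell'\}$ containing $M_1$. Integration by parts gives
\begin{equation}\label{eqStable}
\int_{\Omega'}|d\varphi|^2+\tfrac12(\scal^{\check g}-Q)\varphi^2\geq\tfrac12\int_{\Omega'}Q\varphi^2
\end{equation}
for all $\varphi$ that vanish on $\partial\Omega'$ and are constant near infinity. By approximation this extends to functions that approach a constant at the rate $r^{2-n}$.

By \eqref{eqStable} and the Fredholm alternative, there is a solution of
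\[
-\Delta\varphi+\tfrac12(\scal^{\check g}-Q)\varphi=0,\qquad \varphi|_{\partial\Omega'}=0,\qquad \varphi=1+ar^{2-n}+O(r^{2-n-\epsilon}),
\]
for some $\epsilon>0$. Testing \eqref{eqStable} with the negative part of $\varphi$ and using the strong maximum principle shows that $\varphi>0$ in $\Omega'$. Testing with $\varphi$ itself shows that $a\leq0$.

Let $h=-G(\varrho)$, where $G$ is smooth and nondecreasing on $[0,\ell)$, $G(0)=0$, $G'\leq C/L$ on $[0,2]$, and $G(s)=2/(\ell-s)$ for $s\geq2$. Where $\varrho\geq2$ we have $|dh|\leq h^2$. Fix $L$ so large that $(n-1)|dh|<Q/2$ where $\varrho\leq2$. Put
\[
\tilde g=\varphi^{\frac2{n-1}}\check g,\qquad \tilde K=\varphi^{\frac1{n-1}}h\,\check g .
\]
By \eqref{eqConf} and Young's inequality,
\begin{align*}
\varphi^{\frac2{n-1}}\bigl(\tilde\mu-|\tilde J|_{\tilde g}\bigr)
&\geq\frac Q2+\frac{n|d\log\varphi|^2}{2(n-1)}+\frac{n(n-1)}2h^2-(n-1)|dh|-|h||d\log\varphi|\\
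&\geq\frac Q2+(n-1)(h^2-|dh|)>0 .
\end{align*}
Since $h\to-\infty$ as $\varrho\to\ell$, a level set $\{\varrho=\ell''\}$ with $\ell''$ slightly less than $\ell$ has $\tilde\theta_+<0$. Restrict the data to the component of $\{\varrho\leq\ell''\}$ containing $M_1$. As before, its boundary bounds a compact orientable manifold, which we glue in by Corollary \ref{corFill}. The result has one end, satisfies the strict dominant energy condition, and has coefficient $\alpha+\frac{2a}{n-1}<0$. This contradicts Theorem \ref{thBW}(i). \qed

\end{document}
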